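\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
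\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[2]{\medskip\noindent Step #1: \emph{#2}\par\nopagebreak\smallskip}

\title[Adelic rigidity without superrigidity]{Adelic rigidity without superrigidity: the profinite genus of arithmetic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Higher rank lattices with the congruence subgroup property are classified up to profinite commensurability by adelic data. We treat the cocompact arithmetic lattices $\Delta$ of simplest type in $\Isom(\HH^n)$, $n\ge 4$, for which both superrigidity and the congruence subgroup property fail. We compare them with arbitrary finitely generated residually finite groups $\Gamma$, and prove that every isomorphism $\wh\Gamma\to\wh\Delta$ is induced, up to an inner automorphism, by an embedding $\Gamma\to\Delta$.
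\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R$ be a totally real number field other than $\Q$ and let $n\ge4$. Let $(V,q)$ be a quadratic space over $K$ which has signature $(n,1)$ at the given real place and is positive definite at the other ones. We realize hyperbolic space $\HH^n$ in $V\otimes_K\R$.

\begin{definition}
A \emph{standard lattice} is a subgroup $\Delta\subset\Isom(\HH^n)$ commensurable with the stabilizer of an $\cO_K$-lattice in such a space $V$. A \emph{Grothendieck subgroup} of $\Delta$ is a finitely generated subgroup whose inclusion induces an isomorphism of profinite completions.
\end{definition}

Standard lattices are the cocompact arithmetic lattices of simplest type. If $n$ is even, every cocompact arithmetic lattice is conjugate to one of them.

Kammeyer and Kionke \cite[Theorem~1.2]{KK} classified the lattices in a simple group of higher rank with the congruence subgroup property (CSP). Two of them are \emph{profinitely commensurable}, meaning that their completions have isomorphic open subgroups, exactly if the underlying algebraic groups are isomorphic over the finite adeles. One implication is their adelic superrigidity theorem, which rests on Margulis superrigidity. The other one is CSP. A standard lattice has neither property \cite{Millson,JM}. We show that its profinite commensurability class can be determined nonetheless, and not only among lattices but among all finitely generated residually finite groups.

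\begin{theorem}[Profinite genus]\label{thm:main}
Let $\Delta$ be a standard lattice, let $\Gamma$ be a finitely generated residually finite group, and let $\Psi\colon\wh\Gamma\to\wh\Delta$ be an isomorphism. Then there is $g\in\wh\Delta$ with
\[ g\,\Psi(\Gamma)\,g^{-1}\subseteq\Delta, \]
and the coset $\Delta g$ is unique. Thus the finitely generated residually finite groups with profinite completion $\wh\Delta$ are, up to isomorphism, precisely the Grothendieck subgroups of $\Delta$.
\end{theorem}

Nothing is assumed about $\Gamma$ beyond finite generation and residual finiteness. In particular, linearity is a conclusion. The counterparts of the two main results of \cite{KK} read as follows.

\begin{corollary}[Profinite commensurability classification]\label{cor:class}
A finitely generated residually finite group is profinitely commensurable with a standard lattice $\Delta$ if and only if it is abstractly commensurable with a Grothendieck subgroup of a finite index subgroup of $\Delta$. If such a group is a lattice in $\Isom(\HH^n)$, or is good in the sense of Serre, then it is abstractly commensurable with $\Delta$.
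\end{corollary}

\begin{corollary}[Adelic rigidity]\label{cor:adelic}
In the situation of Theorem~\ref{thm:main}, if $\Delta\subset\mathrm O(V)$, then the composition $\Gamma\to\wh\Delta\to\mathrm O(V\otimes_K\mathbb A_K^f)$ is injective and conjugate into $\mathrm O(V)$. If $\Gamma$ is a lattice in $\Isom(\HH^n)$, then $\Psi$ is induced by an isometry, up to an inner automorphism. Moreover, $\Out(\Delta)\to\Out(\wh\Delta)$ is bijective.
\end{corollary}

So all standard lattices are profinitely solitary in the sense of \cite{KK}. Unlike in higher rank, an adelic isomorphism does not imply profinite commensurability; see Remark~\ref{rem:local}.

In higher rank, the classification of \cite{KK} has been made explicit by Baumann and Kammeyer \cite{BK}. Comparisons with arbitrary finitely generated groups go back to Bridson, McReynolds, Reid and Spitler \cite{BMRS,Spitler}; see also \cite{KS,LR}. Their method starts from the rigidity of linear representations, whereas a standard lattice has finite index subgroups with character varieties of arbitrarily large dimension. For $n=3$, Xu \cite{Xu} proved that lattices are distinguished from one another by their completions; see also Hou \cite[Theorem~2.9]{Hou}. This builds on work of Liu \cite{Liu} on fibered $3$-manifolds, which we do not use. We know of no earlier description of the whole profinite genus of a lattice in dimension $n\ge4$.

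Theorem~\ref{thm:main} does not cover non-cocompact lattices, the remaining arithmetic lattices in odd dimensions, or $n=3$. Nor does it decide whether $\Delta$ has proper Grothendieck subgroups. It shows that these are the only possible obstruction to absolute profinite rigidity.

The substitute for superrigidity is Theorem~\ref{thm:galois}. A $p$-adic representation of $\wh\Gamma=\wh\Delta$ can be Galois conjugated on $\Gamma$ or on $\Delta$, and for Zariski dense representations in $\SL_2$ the two results agree projectively. Moving representations between primes in this way is an idea from \cite{BMRS,Spitler}. Reading off information from twisted cohomology is in the spirit of \cite{Liu}, and Proposition~\ref{prop:integral} is an analogue of the regularity theorems in dimension three \cite{Liu,Hanany,Xu}. The cohomology classes we use are the bending classes of \cite{JM}. From representations we pass to trees as in \cite{MS}, and we take limits as in \cite{Sela,GL}. The comparison of profinite trees follows Wilton and Zalesskii \cite{WZ19}.

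\subsection*{Structure of the article} Section~\ref{sec:tools} contains the geometric preliminaries. In Section~\ref{sec:galois} we compare the two Galois actions and deduce that $\Gamma$ has free image in every free quotient of $\Delta$. In Section~\ref{sec:split} we show that $\Gamma$ virtually splits along each hyperplane. Section~\ref{sec:genus} proves Theorem~\ref{thm:main}, and Section~\ref{sec:cons} derives the corollaries.

\section{Tools from geometric group theory}\label{sec:tools}

Fix a torsion-free normal subgroup $\Delta_0\subset\Delta$ of finite index with $\Delta_0\subset\mathrm{SO}(V)$. The symbols $\Delta_1,\Delta_2,\Delta',\dots$ denote finite index subgroups of $\Delta_0$, and a bar denotes closure in $\wh\Delta$.

A \emph{hyperplane} is always of the form $f^\perp\cap\HH^n$ with $f\in V$ and $q(f)>0$, and we denote it by $f$. These are dense among all real hyperplanes. As $q$ is anisotropic, two distinct hyperplanes either cross or have positive distance. If $U\subset V$ is positive definite of dimension $n-d$, its pointwise stabilizer $\Delta_{1,U}$ acts cocompactly on the $d$-dimensional space $U^\perp\cap\HH^n$. We call $\delta\in\Delta_0$ a \emph{translation} if $\delta-1$ has rank two. These are the nontrivial elements of the groups $\Delta_{0,U}$ with $d=1$. If $d=2$, every nontrivial element of $\Delta_{0,U}$ is a translation, too.

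The group $\Delta_0$ is hyperbolic and virtually compact special \cite{BHW}. We use the following facts.
\begin{enumerate}[(T1)]
\item Quasiconvex subgroups of a hyperbolic virtually compact special group are virtual retracts, so their closures are their profinite completions \cite{HW}. Finite products of cosets of quasiconvex subgroups are closed in the profinite topology \cite{Minasyan}.
\item Quasiconvex subgroups of $\Delta_0$ are good. The group $\wh\Delta_0$ is torsion-free and its closed abelian subgroups are procyclic. If $D\subset\Delta_1$ is quasiconvex and malnormal, then $\ol D$ is malnormal in $\ol\Delta_1$ \cite[Proposition~3.2, Theorems~D and~3.3]{WZ17}.
\item Quasiconvex subgroups $P_1,P_2$ have finite index subgroups $B_i\supseteq P_1\cap P_2$ which generate a quasiconvex subgroup $B_1*_{P_1\cap P_2}B_2$ (\cite{Gitik} and (T1)).
\item Let $D\subset\Delta_1$ be quasiconvex and malnormal. Consider finitely many quasiconvex subgroups $L$ which meet all conjugates of $D$ trivially. Then there is a finite index subgroup $D'\trianglelefteq D$ such that $\Delta_1/\langle\!\langle D'\rangle\!\rangle$ is hyperbolic and virtually compact special, and each $L$ embeds in it as a quasiconvex subgroup (\cite{Wise}, \cite[Corollary~2.8]{AGM16}, \cite[Propositions~4.3 and~4.5]{AGM09}). In particular, $\ol L$ meets all $\ol\Delta_1$-conjugates of $\ol D$ trivially.
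\item A hyperplane stabilizer $\Delta_{1,f}$ has a finite index subgroup which maps onto $\Z$ with finitely generated kernel. This is Kielak's theorem \cite{Kielak}, which applies because the first $\ell^2$-Betti number vanishes in dimension $n-1\ge3$.
\end{enumerate}

\begin{lemma}\label{lem:closure}
For quasiconvex subgroups $P_1,P_2,D\subset\Delta_0$ and $g_1,g_2\in\Delta_0$ we have $\ol{P_1g_1D}\cap\ol{P_2g_2D}=\ol{P_1g_1D\cap P_2g_2D}$.
\end{lemma}
\begin{proof}
Let $y=p_1g_1d_1=p_2g_2d_2$ with $p_i\in\ol P_i$ and $d_i\in\ol D$, and let $N\trianglelefteq\wh\Delta_0$ be open. Pick $a_i\in P_i\cap p_iN$ and $b_i\in D\cap d_iN$, and put $Y_i=a_i(P_i\cap N)g_i(D\cap N)b_i$. Then $y\in\ol Y_1\cap\ol Y_2$, so $1\in Y_1^{-1}Y_2$ by (T1). Any point of $Y_1\cap Y_2$ lies in $yN\cap P_1g_1D\cap P_2g_2D$.
\end{proof}

For profinite trees we refer to \cite{Ribes}. A finite group acting on one fixes a vertex. A group fixing two vertices fixes the geodesic between them. A profinite group without fixed vertex has a unique minimal invariant subtree, and a profinite group with a fixed vertex fixes one in every invariant subtree \cite[2.4.12, 4.1.6, 4.1.8]{Ribes}. An \emph{abstract subtree} of a profinite tree is a subgraph which is connected as an abstract graph. We also need \cite[Theorems~1.7 and~1.10]{WZ19}:
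\begin{enumerate}[(T6)]
\item[(T6)] If the fundamental group of a closed aspherical $d$-manifold is good, and its completion acts on a profinite tree with edge stabilizers of cohomological dimension less than $d-1$, then it fixes a vertex.
\end{enumerate}

Suppose that distinct vectors in $\Delta'e$ define disjoint hyperplanes. They cut $\HH^n$ into \emph{regions}, and we obtain a dual tree $T$ with edge set $\Delta'/D$, where $D=\Delta'_e$ is malnormal. It embeds in the profinite tree $\wh T=\varprojlim(N\cap\Delta')\backslash T$ with edge set $\ol{\Delta'}/\ol D$. By (T2), a nontrivial element of $\ol{\Delta'}$ fixes at most one edge of $\wh T$.

\begin{definition}\label{def:adm}
Such a pair $(\Delta',e)$ is \emph{admissible} if there are families $\cP\subseteq\cL$ of nontrivial quasiconvex subgroups of $\Delta'$, each a finite union of conjugacy classes, with the following properties.
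\begin{enumerate}[(a)]
\item The members of $\cL$ meet $D$ trivially. The members of $\cP$ are of the form $\Delta'_f$, and each vertex stabilizer of $T$ contains one.
\item Let a finite index subgroup $\Delta''\trianglelefteq\Delta'$ act on a set. Suppose that $P\cap\Delta''$ has a fixed point for each $P\in\cP$, and that $L\cap\Delta''$ has at most one for each $L\in\cL$. Then every vertex stabilizer of $\Delta''$ in $T$ has a fixed point.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:adm}
Given $\Delta_1$ and a hyperplane $e$, there is an admissible pair $(\Delta',e)$ with $\Delta_{1,e}\subseteq\Delta'\subseteq\Delta_1$.
\end{proposition}
\begin{proof}
Put $D=\Delta_{1,e}$. Since $D$ is separable, we may assume that the hyperplanes in $E=\Delta_1e$ are pairwise disjoint. Let $\wh E=\ol\Delta_1/\ol D\supset E$. For a hyperplane $f$, the set $E_f\subset E$ of those hyperplanes which meet $f$ is a finite union of $\Delta_{1,f}$-orbits. Call $f$ \emph{free at} $\xi\in\wh E$ if $\xi\notin\ol{E_f}$. This is an open condition on $\xi$. By (T1), $f$ is free at $w\in E$ exactly if it is disjoint from $w$.

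\step{1}{Any two hyperplanes which are free at $\xi$ are joined by a route which is free at $\xi$.}
A \emph{chain} is a finite sequence of hyperplanes in which consecutive members cross. Crossing is an open condition, and each hyperplane is crossed by nearby ones. So a dense subset of a connected open set of real hyperplanes is connected by chains. This applies to the hyperplanes on one side of $e$. As $D$ is finitely generated, there are $D$-invariant families $\cC^+$ and $\cC^-$ on the two sides of $e$, disjoint from $e$, each of which is connected by chains and has finitely many $D$-orbits. For $w=ge$ put $\cC_w^\pm=g\cC^\pm$.

A \emph{route} is like a chain, but we also allow \emph{jumps} between $\cC^+_w$ and $\cC^-_w$ for $w\in E$. It is free at $\xi$ if its members are, and if so are all members of the families $\cC^\pm_w$ used for jumps. This is again an open condition, because $\ol\Delta_{1,w}$ is compact.

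If $\xi\in E$, the claim is now clear. Let $\xi\notin E$. Every nonempty open set of real hyperplanes contains two disjoint hyperplanes $f_1,f_2$. A hyperplane meeting both passes within bounded distance of their common perpendicular, so $E_{f_1}\cap E_{f_2}$ is finite. By Lemma~\ref{lem:closure}, $f_1$ or $f_2$ is free at $\xi$. So the hyperplanes free at $\xi$ are dense, and hence connected by chains.

\step{2}{The choice of $\Delta'$.}
Choose a locally constant function $\xi\mapsto f(\xi)$ on $\wh E$ such that $f(\xi)$ is free at $\xi$ and $f(e)\in\cC^+$. Let $s$ run through a finite symmetric generating set of $\Delta_1$. By Step~1 and compactness, there are finitely many routes and an open subgroup $N\trianglelefteq\ol\Delta_1$ with the following properties. The function $f$ is $N$-invariant. The members of $\cC^\pm$ are free on $Ne$. For all $\xi$ and $s$, one of the routes joins $f(\xi)$ to $sf(s^{-1}\xi)$ and is free on $N\xi$.

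Put $\Delta'=D(N\cap\Delta_1)$, and call a hyperplane or route \emph{clear} if it is free on $Ne=\ol{\Delta'}e$. For $g\in\Delta_1$ let $f_g=gf(g^{-1}e)$. The $g$-translate of the route for $(g^{-1}e,s)$ is clear and joins $f_g$ to $f_{gs}$. Moreover $f_a=af(e)$ for $a\in\Delta'$. Hence any two members of $\Delta'\cC^+\cup\Delta'\cC^-$ are joined by a clear route. All hyperplanes used lie in finitely many $\Delta_1$-orbits. Let $\mathcal A$ be the set of clear hyperplanes in these orbits.

Let $\cP$ consist of the groups $\Delta'_f$ with $f\in\mathcal A$. To get $\cL$, add the groups $\Delta'_f\cap\Delta'_{f'}$ for crossing $f,f'\in\mathcal A$, and the groups $\Delta'_w$ for $w\in E\setminus\Delta'e$. Stabilizers of disjoint hyperplanes intersect trivially, so these groups meet $D$ trivially.

\step{3}{The pair $(\Delta',e)$ is admissible.}
If $\cC^\pm_w$ is clear, it lies in a single region, which is invariant under $\Delta'_w$. If $w\in\Delta'e$, we get in this way the two regions adjacent to $w$, which proves (a). Otherwise both families lie in the region containing $w$. So a clear route changes its region precisely when it jumps across some $w\in\Delta'e$.

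In the situation of (b), let $m_f$ be the unique fixed point of $\Delta''_f$ for $f\in\mathcal A$. Crossing hyperplanes give the same point. So $m_f$ has a constant value $m_w^\pm$ on a clear family $\cC_w^\pm$, and this value is fixed by $\Delta''_w$. For $w\notin\Delta'e$ it follows that $m^+_w=m^-_w$. Now let $f\in\Delta'\cC^\pm$, and let $a\in\Delta''$ stabilize the region of $f$. A clear route from $f$ to $af$ traces a closed path in $T$. A backtrack across $w$ can be replaced by a chain in $\cC^+_w$ or $\cC^-_w$. After removing all backtracks we see that $m_f=m_{af}=am_f$.
\end{proof}

All limits of trees are ultralimits for a fixed nonprincipal ultrafilter, and statements about the $k$-th tree are meant for almost all $k$. Suppose a finitely generated group acts without fixed point on simplicial trees $S_k$. Let $o_k$ minimize the displacement $\lambda_k$ of a finite generating set. Then the group acts without fixed point on the $\R$-tree $\lim(S_k/\lambda_k,o_k)$. We call an action on an $\R$-tree \emph{tame} if, whenever an arc has nontrivial stabilizer, all its subarcs have the same stabilizer and this stabilizer has abelian normalizer.

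\begin{lemma}\label{lem:tame}
\begin{enumerate}[(i)]
\item Let a torsion-free group act on simplicial trees $S_k$ and, by passage to the limit, on a subtree $X$ of $\lim(S_k/\lambda_k,o_k)$. Suppose that no nontrivial element fixes segments of $S_k$ which converge to a nondegenerate arc of $X$. Then the action on $X$ is tame.
\item If a finitely generated group is not virtually abelian and has a nontrivial minimal tame action, then it splits over an abelian subgroup.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) An element $\gamma\ne1$ fixing an arc $I$ must be hyperbolic on $S_k$, with translation length $o(\lambda_k)$, and its axes contain segments converging to $I$. If $\gamma'\neq1$ fixes a subarc, then $[\gamma,\gamma']$ fixes segments converging to that subarc, so it is trivial. Hence $\gamma'$ has the same axis as $\gamma$ and fixes $I$. An element normalizing the stabilizer of $I$ preserves this axis. Only the identity fixes the axis pointwise. As there is no torsion, the normalizer acts by translations and is abelian.

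(ii) The tree is not a line, and unstable arcs have trivial stabilizer. By Guirardel's theorem \cite[Corollary~5.2]{Guirardel}, the group splits over an extension of a cyclic group by an arc stabilizer. Such an extension is abelian by tameness.
\end{proof}

\section{Galois conjugates of representations}\label{sec:galois}

From now on, $\Gamma\subset\wh\Delta$ is a finitely generated subgroup with $\wh\Gamma=\wh\Delta$. We write $\Gamma_1=\Gamma\cap\ol\Delta_1$, and likewise for other finite index subgroups. A \emph{$p$-adic representation} of $\Delta_1$ is a homomorphism $\rho$ to $\GL_N(\cO_k)$, with $k/\Q_p$ finite. It extends to $\ol\Delta_1$, so it is the same as a $p$-adic representation of $\Gamma_1$. Cocycles extend as well, and hence $Z^1(\Delta_1,\rho)=Z^1(\Gamma_1,\rho)$ with coefficients in $k^N$.

Let $A\subset\ol\Z_p$ be a finitely generated ring containing the entries of $\rho(\Gamma_1)$, and let $\sigma\colon A\to\ol\Z_\ell$ be an embedding. We write $\rho^\sigma$ for the $\ell$-adic representation which equals $\sigma\circ\rho$ \emph{on $\Gamma_1$}. A statement holds \emph{for all $\sigma$} if there is a finitely generated $A$ such that it holds for every prime $\ell$ and every embedding $\sigma\colon A\to\ol\Z_\ell$. There are enough such embeddings.

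\begin{lemma}\label{lem:emb}
A finitely generated domain $A$ of characteristic zero embeds in $\ol\Z_\ell$ for almost all $\ell$. For these $\ell$, the residue of the image of a given transcendental element $\kappa\in A$ can be prescribed outside a finite subset of $\ol\F_\ell$.
\end{lemma}
\begin{proof}
Choose a transcendence basis $t_1=\kappa,t_2,\dots,t_d$ and $0\ne g\in\Z[t]$ such that $A$ is integral over $\Z[t,1/g]$. Send the $t_i$ to algebraically independent elements of $\ol\Z_\ell$ at which $g$ is a unit.
\end{proof}

\begin{proposition}\label{prop:inv}
For each $\Delta_1$ and each hyperplane $e$, there is a finite index subgroup $D''\subseteq\Delta_{1,e}$ with the following property. If a $p$-adic representation $W$ of $\Delta_1$ has a nonzero $\Delta_{1,e}$-invariant vector, then $W^\sigma$ has a nonzero $D''$-invariant vector for all $\sigma$.
\end{proposition}
\begin{proof}
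Take $(\Delta',e)$ from Proposition~\ref{prop:adm} and apply (T4) to $D$ and $\cL$. By (T1) and (T5), the quotient has a torsion-free normal subgroup $Q$ of finite index such that, for each $L\in\cL$, some homomorphism $\varphi\colon Q\to\Z$ is nontrivial on $L\cap Q$, with finitely generated kernel on $L\cap Q$ if $L\in\cP$. Let $\Delta''$ be the preimage of $Q$, let $D''=D\cap\Delta''$, and let $\mathbb T$ be the torus of characters of the free abelianization of $Q$. These characters are trivial on the edge stabilizers of $\Delta''$ in $T$.

Let $M$ be any finite dimensional representation of $\Delta'$ over an algebraically closed field of characteristic zero. For all but finitely many scalars $t$, the twist $M\otimes t^\varphi$ has no invariants under $L\cap\Delta''$. If $L\in\cP$, its first cohomology on this group vanishes as well, by the Wang sequence. By semicontinuity, all $\chi$ in a dense Zariski open subset of $\mathbb T$ satisfy
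\[ H^0(L\cap\Delta'',M\otimes\chi)=0\quad(L\in\cL),\qquad H^1(P\cap\Delta'',M\otimes\chi)=0\quad(P\in\cP). \]
For such $\chi$, the vertex stabilizers of $\Delta''$ have no invariants. If $M^{D''}\ne0$, the Mayer--Vietoris sequence gives $H^1(\Delta'',M\otimes\chi)\ne0$. If $M^{D''}=0$, we apply Definition~\ref{def:adm}(b) to the affine action defined by a cocycle. Each vertex stabilizer has a fixed point, and each edge stabilizer has at most one. So the fixed points agree, and $H^1(\Delta'',M\otimes\chi)=0$. Using semicontinuity again, and the density of torsion points in $\mathbb T$, we obtain
\[ M^{D''}\ne0\iff\dim Z^1(\Delta'',M\otimes\chi)>\dim M\ \text{ for all torsion points }\chi\in\mathbb T. \]
For $M=W$ or $M=W^\sigma$, the right hand side can be computed on $\Gamma''$. There it is invariant under field embeddings, since these permute the torsion points of $\mathbb T$.
\end{proof}

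\begin{proposition}\label{prop:transfer}
Let $\rho,\rho'$ be $p$-adic representations of $\Delta_1$ in $\SL_2$, and let $\delta\in\Delta_1$ be a translation with $\rho(\delta)=\rho'(\delta)$. Then there is $m\ge1$ such that $\tr\rho^\sigma(\delta^m)=\tr\rho'^\sigma(\delta^m)$ for all $\sigma$.
\end{proposition}
\begin{proof}
By separability we may assume that $\langle\delta\rangle=\Delta_{1,U}$ with $\dim U=n-1$. We show by induction on $\dim U\ge1$ that if $\rho=\rho'$ on $\Delta_{1,U}$, then $\rho^\sigma$ and $\rho'^\sigma$ have equal traces on a finite index subgroup of $\Delta_{1,U}$ which does not depend on $\sigma$.

If $\dim U=1$, Proposition~\ref{prop:inv} for $W=\Hom(\rho,\rho')$ gives a nonzero $D''$-equivariant map from $\rho^\sigma$ to $\rho'^\sigma$. In $\SL_2$ this forces equal traces: either the map is invertible, or both representations have the same two composition factors $\chi^{\pm1}$.

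Otherwise write $U=U'\oplus Kf$, and apply (T3) to $\Delta_{1,U'}$ and $\Delta_{1,f}$. There is a representation $\rho''$ of the amalgam which is $\rho$ on $B_1$ and $\rho'$ on $B_2$. By (T1) it extends to a finite index subgroup of $\Delta_1$. After passing to a further one, the induction hypothesis applies to $(\rho,\rho'',U')$ and to $(\rho'',\rho',Kf)$.
\end{proof}

A homomorphism $\varphi\colon\Gamma_1\to\Z$ extends to $\ol\Delta_1\to\wh\Z$, and we denote the extension by the same letter. All continuous homomorphisms $\ol\Delta_1\to\wh\Z$ are $\wh\Z$-linear combinations of these.

\begin{proposition}\label{prop:integral}
If $\delta\in\Delta_1$ is a translation and $\varphi\in\Hom(\Gamma_1,\Z)$, then $\varphi(\delta)\in\Z$.
\end{proposition}
\begin{proof}
As $\Q\cap\wh\Z=\Z$, we may pass to powers of $\delta$ and to finite index subgroups. So we may assume that $\delta=\delta_1\delta_2$, where $\delta_1,\delta_2$ freely generate a subgroup of some $\Delta_{1,U}$ with $\dim U=n-2$, and that $\Delta_1$ retracts onto this subgroup. Put $\delta_3=\delta$, $\delta_4=\delta_1\delta_2^{-1}$ and $\varphi_3=\varphi$. All $\delta_i$ are translations, and they are nonzero in $H_1(\Delta_1,\Q)$.

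Let $p$ be a prime at which $\varphi(\delta)$ has nonzero component. Choose $\varphi_1,\varphi_2,\varphi_4\in\Hom(\Gamma_1,\Z)$ such that all $\mu_i=\varphi_i(\delta_i)$ have $p$-component $\mu_{i,p}\ne0$. Some member of a basis of $\Hom(\Gamma_1,\Z)$ takes $\delta_4$ to an element with infinitely many nonzero components. Adding it to $\varphi_4$, or replacing $\varphi_4$ by it, if necessary, we arrange that $\mu_{4,\ell}\ne0$ for infinitely many $\ell$.

Let $\rho\colon\Delta_1\to\SL_2(\Z_p)$ factor through the retraction, with $\rho(\delta_1),\rho(\delta_2)$ close to the identity. Put $M_i=\exp(\mu_{i,p}^{-1}\log\rho(\delta_i))$. Let $\kappa_i$ be an eigenvalue of $M_i$, so that $\lambda_i=\kappa_i^{\mu_i}$ is one of $\rho(\delta_i)$. The representation $\gamma\mapsto M_i^{\varphi_i(\gamma)}$ agrees with $\rho$ at $\delta_i$. By Proposition~\ref{prop:transfer} there is $m$ such that, for all $\sigma$, the matrix $\rho^\sigma(\delta_i)$ has an eigenvalue $\lambda_i'$ with
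\begin{equation}\label{eq:eig} \lambda_i'^{\,m}=\sigma(\kappa_i)^{m\mu_i}. \end{equation}
Both $(\lambda_i)$ and $(\lambda_i')$ satisfy the trace identity
\begin{equation}\label{eq:fricke} (\lambda_1+\lambda_1^{-1})(\lambda_2+\lambda_2^{-1})=\lambda_3+\lambda_3^{-1}+\lambda_4+\lambda_4^{-1}. \end{equation}
We write $h(x)=x-x^{-1}$.

\step{1}{The component $\mu_{3,p}$ is rational.}
Suppose that $\kappa_1,\dots,\kappa_4$ are algebraically independent over $\Q$. By continuity of roots, there are embeddings $\sigma\colon A\to\ol\Z_p$ near the inclusion which fix $\kappa_1,\kappa_2,\kappa_4$ and move $\kappa_3$ to infinitely many nearby values. Then $\lambda'_1,\lambda'_2,\lambda'_4$ stay in a finite set and $\lambda'_3$ does not, contradicting \eqref{eq:fricke}.

So the $\kappa_i$ are dependent for every such $\rho$. By Baire's theorem, they satisfy a fixed polynomial relation as $\rho$ varies in a small ball. There we regard $t_i=\log\lambda_i$ for $i=1,3,4$ as independent analytic coordinates, and $t_2$ as a function of them. The functions $\kappa_i=\exp(t_i/\mu_{i,p})$ for $i=1,3,4$ are algebraically independent over $\ol\Q_p$. So $\kappa_2$ is algebraic over $\ol\Q_p(\kappa_1,\kappa_3,\kappa_4)$, and so are its logarithmic derivatives. By \eqref{eq:fricke}, the quotient of $\partial t_2/\partial t_3$ by $\partial t_2/\partial t_4$ is $h(\lambda_3)/h(\lambda_4)$. Fixing general values of $t_1$ and $t_4$, we see that $\exp(t_3)$ is algebraic over $\ol\Q_p(\exp(t_3/\mu_{3,p}))$. Distinct exponentials are linearly independent, so $\mu_{3,p}\in\Q$.

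Since $\delta$, $\varphi$ and $p$ were arbitrary, all components of all $\mu_i$ are rational.

\step{2}{The element $\mu_3$ is rational.}
Fix $\rho$ with $\lambda_1,\lambda_3,\lambda_4$ algebraically independent over $\Q$. Let $\ell$ be large with $\mu_{4,\ell}\ne0$, and put $c_i=\mu_{i,\ell}/\mu_{i,p}\in\Q$. For $\sigma\colon A\to\ol\Z_\ell$ write $x_i=\sigma(\lambda_i)$. By \eqref{eq:eig}, $\lambda_i'$ is a root of unity times a value of $x_i^{c_i}$. So $d\log\lambda'_i=c_i\,d\log x_i$ in $\Omega_{\ol\Q_\ell/\Q}$. The four forms $d\log x_i$ span a space of dimension three. Hence the two linear relations obtained by differentiating \eqref{eq:fricke} are proportional, and
\[ c_3\,h(\lambda_3')/h(x_3)=c_4\,h(\lambda_4')/h(x_4)\ne0. \]
The left side is algebraic over $\Q(x_3)$ and the right side over $\Q(x_4)$, so both are algebraic numbers. Comparing monomials in $x_3$ gives $c_3=\pm1$ and $\lambda'_3=\pm x_3^{c_3}$.

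Write $\mu_{3,p}=a/b$ and $\nu=2m(b\mu_3-ac_3)\in\wh\Z$. Then $\nu_\ell=0$, and \eqref{eq:eig} gives $\sigma(\kappa_3)^\nu=1$ for every $\sigma\colon A\to\ol\Z_\ell$. By Lemma~\ref{lem:emb}, $\nu$ kills almost all elements of $\ol\F_\ell^{\,\times}$. Therefore $\nu=0$.
\end{proof}

\begin{theorem}[Galois equivariance]\label{thm:galois}
Let $\rho$ be a Zariski dense $p$-adic representation of $\Delta_1$ in $\SL_2$. For all $\sigma$, the representations $\rho^\sigma$ and $\sigma\circ\rho$ of $\Delta_1$ are conjugate in $\PGL_2(\ol\Q_\ell)$.
\end{theorem}
\begin{proof}
Write $\rho_1=\rho^\sigma$ and $\rho_2=\sigma\circ\rho$. Both are Zariski dense, because $\Gamma_1$ and $\Delta_1$ have the same closure in every adic representation.

Let $\delta\in\Delta_1$ be a translation, and let $\Delta_2$ retract onto $\langle\delta\rangle$. By Proposition~\ref{prop:integral}, the values $\varphi(\delta)$ for $\varphi\in\Hom(\Gamma_2,\Z)$ form a subgroup of $\Z$. It is dense in $\wh\Z$, so $\varphi(\delta)=1$ for some $\varphi$. Proposition~\ref{prop:transfer}, applied to $\rho$ and $\gamma\mapsto\rho(\delta)^{\varphi(\gamma)}$, gives $m(\delta)\geq 1$ with
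\begin{equation}\label{eq:traces} \tr\rho_1(\delta^{m(\delta)})=\tr\rho_2(\delta^{m(\delta)}) \end{equation}
for all $\sigma$. These are polynomial equations over $\Q$ in the pair $(\rho_1,\rho_2)$, so finitely many of them imply the rest. Thus a single ring $A$ works for all $\delta$. Fix $\sigma$ on $A$. A finitely generated field has only finitely many roots of unity in its extensions of degree at most four. So \eqref{eq:traces} holds with an exponent $m$ independent of $\delta$.

Call two Zariski dense representations of finite index subgroups \emph{equivalent} if they are projectively conjugate on a further such subgroup. The conjugating element is unique, so it suffices to show $[\rho_1]=[\rho_2]$. Assume the contrary. The group $\mathrm O(V)$ commensurates $\Delta$ and hence acts on the classes. Let $\theta$ be conjugation by a reflection. For $g$ in a finite index subgroup, $\theta(g)g^{-1}$ lies in $\Delta_1$ and is a product of two reflections, so it is trivial or a translation. Hence
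\[ \tr\bigl(\rho_1(\theta g)\rho_1(g)^{-1}\bigr)^m=\tr\bigl(\rho_2(\theta g)\rho_2(g)^{-1}\bigr)^m. \]
Suppose $[\rho_2\theta]\ne[\rho_1]$. By Goursat's lemma, the identity component of the Zariski closure of $(\rho_1,\rho_1\theta,\rho_2,\rho_2\theta)$ is the product of those for the first two and the last two entries. So the right hand side is constant on the second factor. This factor is therefore not $\SL_2\times\SL_2$, that is, $[\rho_2\theta]=[\rho_2]$. By symmetry, every reflection preserves the set $\{[\rho_1],[\rho_2]\}$.

Thus the stabilizer $B\subseteq\mathrm O(V)$ of $[\rho_2]$ has index at most two. The conjugating elements define a homomorphism $B\to\PGL_2(\ol\Q_\ell)$ which extends $\rho_2$. The sign changes of an orthogonal basis give a subgroup $(\Z/2)^n\subset B$, whose image has order at most four. So the kernel contains a noncentral element. As $\dim V\ge5$, the commutator subgroup of $\mathrm O(V)$ is simple modulo its center \cite{Kneser}. Hence the image of $B$ is solvable, contradicting Zariski density.
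\end{proof}

\begin{theorem}[Free quotients]\label{thm:free}
Let $\psi\colon\Delta_1\to F$ be an epimorphism onto a nonabelian free group. Then the image of $\Gamma_1$ in $\wh F$ is free.
\end{theorem}
\begin{proof}
Let $(F_j)$ be a cofinal chain of normal subgroups of finite index in $F$, and let $\Gamma_{(j)}\subseteq\Gamma_1$ be the preimage of $\wh F_j$. Fix $j$ for the first two steps. Choose a basis $N_1,N_2,N_3$ of $\mathfrak{sl}_2(\Z)$ consisting of nilpotent matrices. Sending the $i$-th basis element of $F_j$ to $(1+x_{i1}N_1)(1+x_{i2}N_2)(1+x_{i3}N_3)$ defines $r\colon F_j\to\SL_2(\Z[x])$. For a tuple $a$ in $\ol\Z_p$ we obtain a $p$-adic representation $r_a$. By Hensel's lemma, every representation $F_j\to\SL_2(\cO_k)$ with trivial reduction is of this form. Call $a$ \emph{generic} if its entries are algebraically independent. Then $r_a$ is Zariski dense. For $\gamma\in\Gamma_{(j)}$ put $f_\gamma(a)=\tr\Ad r_a(\gamma)$. This is continuous in $a$.

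\step{1}{The function $f_\gamma$ is a polynomial over $\Q$ which does not depend on $p$.}
For generic $a$, Theorem~\ref{thm:galois} says that $\sigma(f_\gamma(a))=f_\gamma(\sigma a)$ for all $\sigma$. Let $a'$ be generic for a prime $p'$, and let $A,A'$ be the rings belonging to $a,a'$. Embed them in a common field so that $a$ and $a'$ get identified. By Lemma~\ref{lem:emb}, the ring they generate embeds in some $\ol\Z_\ell$. So $f_\gamma(a)$ and $f_\gamma(a')$ get identified, whichever embeddings we chose. For $a'=a$ this shows $f_\gamma(a)\in\Q(a)$. In general it shows that $f_\gamma$ is given on all generic tuples by one rational function over $\Q$. If its denominator were not constant, it would have a zero in $\ol\Q$ at which the numerator does not vanish. This point is integral at some $p$, and $f_\gamma$ would be unbounded nearby. But $f_\gamma$ takes values in $\ol\Z_p$.

\step{2}{For generic $a$, the group $\Ad r_a(\Gamma_{(j)})$ is free.}
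By irreducibility, $\gamma$ lies in the kernel $K_j$ exactly if $f_{\gamma\gamma'}=f_{\gamma'}$ for all $\gamma'$. So $K_j$ does not depend on $p$ and on the generic tuple $a$. Extend the valuation $-\deg$ of $\Q(a)$ to a discrete valuation of the finitely generated field containing the entries of $r_a(\Gamma_{(j)})$. Then $\Gamma_{(j)}/K_j$ acts without inversion on the Bruhat--Tits tree.

If $\gamma$ fixes a vertex, then $f_\gamma$ is constant, and equal to $f_\gamma(0)=3$. So $\pm r_{a'}(\gamma)$ is unipotent for every $a'$. The norm one group of the quaternion division algebra over $\Q_p$ is compact, and each of its open subsets is Zariski dense in $\SL_2$. By Baire's theorem, some generic $r_{a'}$ takes values in this group. It has no nontrivial unipotent elements, so $\gamma\in K_j$. Thus the action on the tree is free.

\step{3}{The groups $K_j$ stabilize.}
By continuity, $K_j$ consists of those $\gamma\in\Gamma_{(j)}$ which are sent to $\pm1$ by all adic representations of $F_j$ in $\SL_2$ with trivial reduction, at all primes. Hence $K_j\trianglelefteq\Gamma_1$, $K_{j+1}\subseteq K_j$, and $\bigcap_jK_j$ is the kernel of $\Gamma_1\to\wh F$. Diagonal representations show that $K_j$ dies in the abelianization of $\wh F_j$.

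The group $\Gamma_1/K_j$ is torsion-free. Otherwise it has an element of prime order $\ell$, represented by some $\gamma\notin\Gamma_{(j)}$. The open subgroup of $\wh F$ generated by $\wh F_j$ and the image of $\gamma$ is free. So its quotient $\Z/\ell$ by $\wh F_j$ lifts to a homomorphism to $\Z_\ell$, which does not kill $\gamma^\ell\in K_j$. This is a contradiction.

By Stallings' theorem, the groups $\Gamma_1/K_j$ are free. Their ranks are nondecreasing and bounded, and free groups of finite rank are Hopfian. So the chain $(K_j)$ becomes constant.
\end{proof}

\section{Splittings along hyperplanes} \label{sec:split}

In this section we fix an admissible pair $(\Delta',e)$ with trees $T\subset\wh T$. We write $D=\Delta'_e$ and $G=\Gamma'$.

\begin{theorem}\label{thm:split}
The group $G$ preserves an abstract subtree $S\subset\wh T$, and acts transitively on its edges.
\end{theorem}

For an edge $\xi$ of $\wh T$, let $G_\xi$ be its stabilizer in $G$. These groups intersect pairwise trivially. A subgroup of some $G_\xi$ is called \emph{peripheral}. A nontrivial one-edge splitting of $G$ over $C$ is called \emph{visible} if it is an HNN extension, or if the closures of both vertex groups are larger than $\ol C$. Since $\wh G=\ol{\Delta'}$, the Bass--Serre tree of a visible splitting maps to a profinite tree $\wh S$ on which $\ol{\Delta'}$ acts without fixed vertex and with edge set $\ol{\Delta'}/\ol C$ \cite[6.3.5, 6.5.3]{Ribes}.

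\begin{lemma}\label{lem:abelian}
The group $G$ does not split over an abelian subgroup.
\end{lemma}
\begin{proof}
By (T2) and (T6), such a splitting is not visible. So $G=G_1*_CG_2$ with $C\ne G_2\subseteq\ol C$. Then $G_2$ is abelian, and $G_2/C$ is a nontrivial finitely generated abelian quotient of $G$. It has a nontrivial finite quotient, which contradicts $G_2\subseteq\ol C$.
\end{proof}

\begin{lemma}\label{lem:Sk}
There are actions of $G$ on simplicial trees $S_k$, without inversions, with the following properties.
\begin{enumerate}[(i)]
\item Each $G_\xi$ fixes a vertex of each $S_k$.
\item If finitely many elements fix a common edge of $S_k$ for infinitely many $k$, they generate a peripheral subgroup.
\item Every dense subgroup of $G$ contains an element which is hyperbolic on all $S_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(\Delta_{(k)})$ be a cofinal chain of normal subgroups of finite index in $\Delta'$. Let $R_k$ be generated by the vertex stabilizers of $\Delta_{(k)}$ in $T$. The group $Q_k=\Delta'/R_k$ acts on the tree $R_k\backslash T$ with finite stabilizers. Its subgroup $F_k=\Delta_{(k)}/R_k$ is the fundamental group of the graph $\Delta_{(k)}\backslash T$, and we may assume it nonabelian. By Theorem~\ref{thm:free}, the image of $G$ in $\wh Q_k$ is virtually free. Let $S_k$ be the tree of a reduced decomposition of this image as a finite graph of finite groups.

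Property (i) holds because $G_\xi$ has finite image. For (iii), take an element with nontrivial image in $\wh F_1$. It has infinite order in all $\wh Q_k$.

For (ii), consider an edge of $S_k$ with endpoints $u,u'$. Their finite stabilizers fix vertices $v,v'$ of the profinite tree of $\wh Q_k$, and we can arrange $v\ne v'$. Indeed, if $u$ and $u'$ lie in different orbits, their stabilizers generate an infinite group. If $u'=tu$, then $t$ has infinite order and we take $v'=tv$. So the stabilizer of the edge fixes an edge of that profinite tree. Its preimage in $G$ therefore lies in a conjugate of $\ol D\,\ol\Delta_{(k)}$. Now (ii) follows by compactness.
\end{proof}

\begin{proposition}\label{prop:visible}
The group $G$ has a visible splitting over a peripheral subgroup.
\end{proposition}
\begin{proof}
Assume that it has none. Let $\cS$ be the class of simplicial $G$-trees with peripheral edge stabilizers in which every $G_\xi$ fixes a vertex.

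\step{1}{There is a decomposition of $G$ as a star of groups, with center $Z$, peripheral leaves $G_1,\dots,G_r$ and edge groups $C_1,\dots,C_r$, such that $Z$ is dense and each element of $Z$ is elliptic in every tree of $\cS$. We allow $r=0$.}
Consider a minimal tree in $\cS$. Its edge groups are nontrivial by Lemma~\ref{lem:abelian}. By assumption, each edge of the quotient graph separates, and the group on one side lies in the closure of the edge group, hence is peripheral. Orient the edge toward that side. If two edges pointed to the same vertex, $G$ would be generated by two peripheral groups with nontrivial intersection, and so would be peripheral. Thus all edges point away from one vertex. Collapsing the edges not adjacent to it yields a \emph{star} in $\cS$ with the same elliptic elements and with dense center.

In the tree of a star, no $\gamma\ne1$ fixes a path of length three. Otherwise $\gamma$ fixes two edges at a central vertex, and the stabilizers of their leaves lie in the same $G_\xi$. One of the two edges separates its leaf from a fixed vertex of $G_\xi$. The stabilizer of this leaf then fixes the edge, contrary to minimality.

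The edge groups of a tree in $\cS$ are elliptic in every other one. So for any two trees in $\cS$ there is a third one whose elliptic subgroups are those elliptic in both \cite[Proposition~2.2]{GL}. As $G$ is countable, there is a sequence of stars such that every element which is hyperbolic in some tree of $\cS$ is hyperbolic in almost all of them. By Lemmas~\ref{lem:tame} and~\ref{lem:abelian}, the minimal displacement of a generating set of $G$ is bounded along this sequence. So the sequence has a simplicial limit tree. Its edge stabilizers are peripheral, peripheral elements are elliptic, and no $\gamma\ne1$ fixes a path of length three. Hence it belongs to $\cS$. The associated star is as required.

\medskip
Choose $1\ne c_i\in C_i$, and let $G_i\subseteq G_{\xi_i}$. Choose a finitely generated subgroup $Z_0\subseteq Z$ which contains the $c_i$ and an element as in Lemma~\ref{lem:Sk}(iii), and which generates $Z$ together with the $C_i$. Let $\lambda_k\ge1$ be the minimal displacement of a generating set of $Z_0$ on $S_k$, attained at the vertex $o_k$. Let $S^*$ be the ultraproduct of the trees $S_k$, with base point $o=(o_k)$. Call a nondegenerate segment $I=(I_k)$ of $S^*$ \emph{long} if $|I_k|\ge\varepsilon\lambda_k$ for some $\varepsilon>0$.

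\step{2}{No element $\gamma\ne1$ of $G$ fixes a long segment which lies in the convex hull of $Go$ and on the axis of some $g\in Z$.}
Suppose that $I$ is such a segment. By Lemma~\ref{lem:Sk}(ii), the stabilizer of an edge of $S^*$, if nontrivial, lies in a unique $G_\xi$. We call $\xi$ the \emph{label} of the edge. Choose a vertex $x_\xi\in S^*$ fixed by $G_\xi$. Two edges in one $G$-orbit with the same label $\xi$ lie in one $G_\xi$-orbit, so they have the same distance from $x_\xi$. All edges of $I$ have the same label $\xi$. After halving $I$, the distance from $x_\xi$ is monotone on $I$. Then distinct edges of $I$ lie in distinct $G$-orbits.

Let $q_i$ be the projection of $o$ to $\Fix(c_i)$. Let $\cK=(\cK_k)$ be the convex hull of $o$, its translates under the generators of $Z_0$, and the $q_i$. There is a constant $M$ with $2|\cK_k|\le M|I_k|$. For a finite set $B\subset G$, the sets $By$ are disjoint as $y$ runs through the edges of $I_k$. So some $y$ has $\#(By\cap\cK_k)\le M$. A diagonal argument gives an edge $y$ of $I$ with $\#(Gy\cap\cK)\le M$.

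The edges of $[q_i,x_{\xi_i}]$ have label $\xi_i$, so at most one of them lies in $Gy$. Let $\cK^+$ be the union of $\cK$ and these segments. As $Z_0$ and the $G_{\xi_i}$ generate $G$, the set $G\cK^+$ is convex, and each of its segments is covered by finitely many translates of $\cK^+$. Collapsing all its edges outside $Gy$ therefore gives a simplicial $G$-tree with peripheral edge stabilizers. Peripheral elements are elliptic in it. A geodesic contains at most two edges with a given label, so no $G_\xi$ fixes an end without fixing a vertex. Thus this tree belongs to $\cS$. But $g$ translates the edge $y$ along its axis, so $g$ is hyperbolic in it. This contradicts Step~1.

\step{3}{The group $G$ has a nontrivial minimal tame action.}
Let $X=\lim(S_k/\lambda_k,o_k)$, and let $X_0$ be the minimal subtree of $Z_0$. It is a union of axes. By Step~2, no nontrivial element fixes segments converging to a nondegenerate arc of $X_0$. The element $c_i$ fixes a point $p_i\in X_0$, which is the limit of points $p_{i,k}\in\Fix(c_i)$.

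We claim that each $c\in C_i$ moves $p_{i,k}$ by $o(\lambda_k)$. If not, the segment from $(p_{i,k})$ to $\Fix(c)$ is long. It points toward $x_{\xi_i}$, so it is fixed by $c_i$. Take $g\in Z_0$ whose axis in $X$ contains $p_i$. The overlap of our segment with the axis of $g$ is not long. So the bridge from that axis to $\Fix(c)$ contains a long segment fixed by $c_i$. This bridge lies in the convex hull of $Go$ and on the axis of $cg\in Z$, contradicting Step~2.

Thus $Z$ acts on $X$, the group $C_i$ fixes $p_i$, and $X_Z=ZX_0$ is a subtree. The action on $X_Z$ is tame by Lemma~\ref{lem:tame}(i), and nontrivial peripheral elements fix no arc of $X_Z$. In the tree of the star, replace each central vertex by a copy of $X_Z$, and collapse the edges, attaching them at the translates of the $p_i$. We obtain a nontrivial minimal action of $G$ on an $\R$-tree. An element fixing arcs in two different copies is peripheral, hence trivial. So an arc with nontrivial stabilizer lies in a single copy, and the normalizer of this stabilizer preserves that copy. Therefore the action is tame.

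\medskip
Step~3 contradicts Lemmas~\ref{lem:tame}(ii) and~\ref{lem:abelian}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Take a splitting over $C$ as in Proposition~\ref{prop:visible}, with profinite tree $\wh S$. It suffices to show that $\wh S$ is equivariantly isomorphic to $\wh T$, for then the image of the Bass--Serre tree is as required.

The edge stabilizers of $\wh S$ lie in conjugates of $\ol D$. By (T4), the closure of each $L\in\cL$ acts with trivial edge stabilizers, so $L$ fixes at most one vertex. By (T6), each $P\in\cP$ fixes a vertex. By admissibility, the stabilizer of each vertex $v$ of $T$ fixes a unique vertex $\iota(v)$ of $\wh S$. Let $v^\pm$ be the endpoints of $e$. Then $\iota(v^+)\ne\iota(v^-)$, since otherwise $\iota$ would be constant and $\ol{\Delta'}$ would fix a vertex. So $\ol D$ fixes the geodesic between these vertices, and in particular an edge.

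By malnormality, $\ol C$ is conjugate to $\ol D$, and $\ol D$ fixes only one edge. This edge therefore joins $\iota(v^+)$ and $\iota(v^-)$. So $\iota$ extends to an equivariant morphism $\wh T\to\wh S$ which is bijective on edges. It is also injective on vertices, since a chain joining two identified vertices would map to a nonzero cycle in $\wh S$.
\end{proof}

\section{The profinite genus}\label{sec:genus}

It remains to show that the abstract subtrees of Theorem~\ref{thm:split} fit together. In the first two lemmas, $T\subset\wh T$ are the trees of an admissible pair $(\Delta',e)$.

\begin{lemma}\label{lem:pairs}
If $g\in\ol{\Delta'}$ maps two distinct edges of $T$ into $T$, then $g\in\Delta'$.
\end{lemma}
\begin{proof}
Call the edges $w,w'$. We may assume $gw=w$, so that $g\in\ol{\Delta'_w}$. The orbit $\Delta'_ww'$ is closed in $T$ by (T1). So $gw'=dw'$ with $d\in\Delta'_w$, and $d^{-1}g$ fixes two edges.
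\end{proof}

\begin{lemma}\label{lem:axis}
Let $x\in\ol{\Delta'}$ translate a line $\alpha$ in an abstract subtree of $\wh T$, and let $C=\ol{\langle x\rangle}$. Then $C$ acts freely on $\ol\alpha=C\alpha$, and the quotient is a finite circuit. Every line in $\ol\alpha$ is a $C$-translate of $\alpha$, and $\ol\alpha$ is the unique minimal $C$-invariant subtree of $\wh T$.
\end{lemma}
\begin{proof}
An element of $C$ fixing a vertex $v$ of $\ol\alpha$ also fixes $xv\neq v$, so it fixes an edge $w$. It then fixes $xw\ne w$ and is trivial. For every $C$-invariant profinite subtree $Y\subseteq\ol\alpha$ we thus have $H_1(C\backslash Y,\F_p)=C/C^p$ for all $p$. So the finite connected graph $C\backslash Y$ has first Betti number one. As $C\backslash\ol\alpha$ has no vertex of valence one, it is a circuit and equals $C\backslash Y$. All assertions follow.
\end{proof}

Choose finitely many $\Delta_0$-orbits of hyperplanes which cut $\HH^n$ into chambers of bounded diameter. By Proposition~\ref{prop:adm} and conjugation, their union is the union of the orbits $\Delta'_je_j$ for finitely many admissible pairs $(\Delta'_j,e_j)$, $j=1,\dots,s$. Let $T_j\subset\wh T_j$ be their trees, and let $S^j\subset\wh T_j$ be given by Theorem~\ref{thm:split}. Let $\Delta_*\trianglelefteq\Delta$ be of finite index and contained in all $\Delta_j'$.

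\begin{proposition}\label{prop:axes}
If $x\in\Gamma_*$ is hyperbolic on $S^1$, then its axis lies in a $\ol{\Delta_1'}$-translate of $T_1$.
\end{proposition}
\begin{proof}
Put $C=\ol{\langle x\rangle}$. Let $Y_j\subset\wh T_j$ be the closure of the axis of $x$ in $S^j$, or a fixed vertex if $x$ is elliptic there. Let $N\trianglelefteq\ol\Delta_*$ be open, and put $U=CN$. Call an edge of $T_j$ \emph{essential} if it lies in $NY_j$. The other edges define a $(U\cap\Delta)$-invariant family of hyperplanes.

\step{1}{Some component of the complement of the inessential hyperplanes is unbounded.}
We remove the inessential hyperplanes of $T_1,\dots,T_s$ in turn. At each stage we find a complementary component $\Omega$ such that its stabilizer $B$ in $U\cap\Delta$ has a $U$-conjugate of $C$ in its closure. Note that $\Omega$ is convex and $B$ acts cocompactly on $\ol\Omega$, so $B$ is quasiconvex. We start with $\Omega=\HH^n$.

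Given $\Omega$, consider the tree dual to the inessential hyperplanes of the next $T_j$. The group $C$ fixes a vertex of its profinite completion, namely the image of $Y_j$. The regions meeting $\Omega$ span a subtree with finitely many $B$-orbits. The conjugate of $C$ in $\ol B$ preserves the closure of this subtree, so it fixes a vertex there. Up to $\ol B$, this vertex is a region $\Omega'$ meeting $\Omega$. By Lemma~\ref{lem:closure}, its stabilizer in $\ol B$ is the closure of the stabilizer of $\Omega\cap\Omega'$. This completes the induction. At the end $B$ is nontrivial, hence infinite, and $\Omega$ is unbounded.

\step{2}{A nontrivial element of $C$ is conjugate into $\Delta_*$.}
Fix a large integer $R$. The chambers are bounded, so a geodesic segment in $\Omega$ of suitable length, independent of $N$, crosses $R$ consecutive edges of some $T_j$. They all lie in $NY_j$. Up to $\Delta_*$, there are only finitely many such edge paths. Letting $N$ shrink, compactness gives an index $j$, a reduced edge path $w_1,\dots,w_R$ in $T_j$ and $g\in\ol\Delta_*$ with $gw_i\in Y_j$ for all $i$.

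By Lemma~\ref{lem:axis}, each $Y_j$ contains only finitely many $C$-orbits of ordered pairs of adjacent edges. So if $R$ is large, some $1\ne c\in C$ maps $(gw_a,gw_{a+1})$ to $(gw_b,gw_{b+1})$ with $a\ne b$. By Lemma~\ref{lem:pairs}, $h=g^{-1}cg\in\Delta_*$.

\medskip
The element $c$ acts freely on $Y_1$, so $h$ has no fixed vertex in $\wh T_1$ and has an axis $\beta\subset T_1$. By Lemma~\ref{lem:axis}, $g\ol\beta$ is the minimal invariant subtree of $\ol{\langle c\rangle}$, so it lies in $Y_1$. Thus the line $g\beta$ is a $C$-translate of the axis of $x$.
\end{proof}

\begin{lemma}\label{lem:normalizer}
If $y\in\wh\Delta$ conjugates a profinitely dense subgroup of $\Delta_*$ into $\Delta_*$, then $y\in\Delta$.
\end{lemma}
\begin{proof}
We may assume $y\in\ol\Delta_*$. The dense subgroup contains elements $x_1,x_2$ which are hyperbolic on $T_1$ and satisfy $\langle x_1\rangle\cap\langle x_2\rangle=1$. Put $x_i'=yx_iy^{-1}$. By Lemma~\ref{lem:axis}, $y$ maps the axis of $x_i$ to an $\ol{\langle x_i'\rangle}$-translate of the axis of $x'_i$. By Lemma~\ref{lem:pairs}, $y\in\ol{\langle x'_i\rangle}\,\delta_i$ for some $\delta_i\in\Delta_1'$. By Lemma~\ref{lem:closure}, $y$ lies in the closure of $\langle x'_1\rangle\delta_1\cap\langle x'_2\rangle\delta_2$, which has at most one element.
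\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We identify $\Gamma$ with $\Psi(\Gamma)$. The group $\Gamma_1'$ is transitive on the edges of $S^1$ and fixes no vertex, so its finite index subgroup $\Gamma_*$ acts minimally. Nontrivial elements fix at most one edge, and $\Gamma_*$ is not virtually abelian, so the action is irreducible. Hence any two edges of $S^1$ lie on a common axis \cite[Lemma~4.3]{Paulin}. By Proposition~\ref{prop:axes}, any two edges of $S^1$ lie in a common $\ol{\Delta'_1}$-translate of $T_1$.

After conjugating $\Gamma$, we may assume that two distinct edges $w_1,w_2$ of $S^1$ lie in $T_1$. Let $D_1,D_2$ be their stabilizers in $\Delta'_1$, and let $\xi$ be any edge of $S^1$. Applying the last statement to $(w_i,\xi)$, we get $\xi\in\ol D_iw_i'$ for some edges $w'_i$ of $T_1$. The hyperplanes in $D_1w'_1\cap D_2w'_2$ have fixed distances from $w_1$ and $w_2$. So they pass within bounded distance of the common perpendicular of $w_1$ and $w_2$, and there are only finitely many of them. By Lemma~\ref{lem:closure}, $\xi$ is one of them.

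Thus $S^1\subseteq T_1$, and Lemma~\ref{lem:pairs} gives $\Gamma_*\subseteq\Delta_*$. Since $\Gamma$ normalizes $\Gamma_*$, Lemma~\ref{lem:normalizer} yields $\Gamma\subseteq\Delta$. The same lemma shows that the coset $\Delta g$ is unique.
\end{proof}

\section{Consequences on profinite rigidity}\label{sec:cons}

\begin{lemma}\label{lem:full}
Let $\Gamma$ be a Grothendieck subgroup of a standard lattice $\Delta$. If $\Gamma$ is good, or isomorphic to a lattice in $\Isom(\HH^n)$, then $\Gamma=\Delta$.
\end{lemma}
\begin{proof}
In both cases $H^n(\Gamma_0,\F_2)\ne0$. In the first case this group equals $H^n(\wh\Delta_0,\F_2)=H^n(\Delta_0,\F_2)$. In the second case the lattice is cocompact, because $\Delta$ does not contain $\Z^2$. So the manifold $\Gamma_0\backslash\HH^n$ is closed. Hence $\Gamma$ has finite index in $\Delta$, and it is dense.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:class} and~\ref{cor:adelic}]
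Finite index subgroups of a standard lattice are standard, and goodness passes to finite index subgroups. So Corollary~\ref{cor:class} follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:full}, applied to subgroups of finite index with isomorphic completions.

The first assertion of Corollary~\ref{cor:adelic} is immediate from Theorem~\ref{thm:main}. If $\Gamma$ is a lattice, then $g\Psi(\Gamma)g^{-1}=\Delta$ by Lemma~\ref{lem:full}, and Mostow rigidity provides the isometry. For $\Gamma=\Delta$ this shows that $\Out(\Delta)\to\Out(\wh\Delta)$ is onto. It is injective by Lemma~\ref{lem:normalizer}.
\end{proof}

\begin{remark}\label{rem:local}
Let $n$ be even and let $K/\Q$ be non-Galois, say $\tau(K)\ne K$ for an embedding $\tau\colon K\to\R$. Scale $q$ to have determinant one. By the existence theorem for forms with prescribed local invariants, there is a form $q'$ which agrees with $q$ at all finite places, but has the signatures at $\mathrm{id}$ and $\tau$ interchanged. The groups $\mathrm{Spin}(q)$ over $K$ and $\mathrm{Spin}(\tau q')$ over $\tau(K)$ are locally isomorphic in the sense of \cite{KK}. Their lattices have different trace fields in $\R$, so they are not commensurable. By Corollary~\ref{cor:class}, they are not profinitely commensurable either. Thus the classification by local isomorphism classes in \cite[Theorem~1.2]{KK} is false for $\mathrm{SO}(n,1)$, and the correct invariant is the global one.
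\end{remark}

\end{document}
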